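# Expansion from doubly logarithmically many random elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the average of any nontrivial irreducible unitary representation of dimension $d$ over $O(\log\log d)$ random group elements has small norm. This is optimal and proves a conjecture of Zhao. It follows that the number of affine maps needed to rule out almost invariant dense subsets of $\mathbb F_p$ has order $\log\log p$. We then show that $O(\log\log n)$ random permutations generate an expander Cayley graph of $S_n$, where the Alon–Roichman theorem gives $O(n\log n)$. For every nonabelian finite simple group $G$, $O(\log\log|G|)$ random elements suffice.

## 1. Introduction

Green's Problem 90 asks how many affine symmetries a dense subset of $\mathbb F_p$ can nearly have. Ma, Tang and Xu [MTX] showed that a set of density $1/2$ can be almost invariant under all maps $ax+b$ with $1\le|a|\le K$ and $|b|\le K$ exactly when $K=o(\log p)$. Their proof depends on the coefficients being small integers.

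The affine group acts irreducibly on the functions of mean zero on $\mathbb F_p$. So for arbitrary maps the problem is an instance of a general question: *how many group elements are needed to produce a spectral gap in an irreducible representation?*

Throughout, representations are unitary, and random group elements are independent and uniform. "With high probability" means with probability tending to $1$. Constants $c,C$ are absolute, and $C_\varepsilon$ depends only on $\varepsilon$.

### One irreducible representation

The Alon–Roichman theorem [AR], in its matrix concentration form [AW, LR], shows that $O(\varepsilon^{-2}\log 2d)$ random elements bring the norm of the average below $\varepsilon$. Wigderson conjectured that boundedly many suffice. Lovett, Moore and Russell [LMR] disproved this with examples needing $\Omega(\log\log|G|)$ random elements, and posed the problem of closing the gap.

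Zhao [Zh], using a construction of Tao [Ta], showed that $\mathrm{Aff}(\mathbb F_p)$ needs $\Omega(\log\log p)$ elements however they are chosen. He conjectured that $O(\log\log|G|)$ elements always suffice, and that random ones work [Zh, Conjecture 3 and its random version in Conjecture 5]. To my knowledge the logarithmic upper bound had not been improved. We prove the conjecture, with the optimal dependence on $\varepsilon$ as $d\to\infty$.

**Theorem 1.** *Let $0<\varepsilon\le 1/2$. Let $U_1,\dots,U_k$ be independent random $d\times d$ matrices with*
$$\mathbb EU_i=0,\qquad \|U_i\|\le1,\qquad \mathbb E|\langle x,U_iy\rangle|^2\le 1/d\quad\text{for all unit vectors }x,y. \tag{1}$$
*If*
$$k\ge \frac{C}{\varepsilon^2}\left(\log\frac1\varepsilon+\frac{\log\log 3d}{\log(1/\varepsilon)}\right),$$
*then $\|\frac1k\sum_iU_i\|\le\varepsilon$ with probability at least $1-e^{-\varepsilon^2k/25}$. In particular, this holds for $U_i=\rho(g_i)$, where $\rho$ is any nontrivial irreducible representation of dimension $d$ of a finite or compact group.*

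*Conversely, fix $\varepsilon$. There are irreducible representations of finite groups, with $d\to\infty$, for which $\|\frac1k\sum_i\rho(g_i)\|>\varepsilon$ with high probability whenever $k\le \frac{\log\log d}{10\,\varepsilon^2\log(1/\varepsilon)}$.*

For representations, (1) is Schur orthogonality. Since (1) involves only two moments, $O(\log\log n)$ independent samples from any pairwise independent family of permutations of $n$ points form an expander. Likewise, $O(\log\log n)$ samples from any unitary $2$-design on $\mathbb C^n$ form a quantum expander. Earlier results for designs [La], based on [BvH], give an optimal gap but need more than $(\log n)^4$ samples.

**Corollary 2.** *Let $p\to\infty$ through primes.*

*(a) If $k\ge C_\varepsilon\log\log p$, then with high probability $k$ random maps $\phi_i\in\mathrm{Aff}(\mathbb F_p)$ satisfy*
$$\frac1k\sum_i|A\triangle\phi_i(A)|\ge 2(1-\varepsilon)|A|\Big(1-\frac{|A|}p\Big)\qquad\text{for all }A\subset\mathbb F_p .$$

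*(b) If $k=o(\log\log p)$, then for any $\phi_1,\dots,\phi_k\in\mathrm{Aff}(\mathbb F_p)$ there is a set $A$ of density $1/2+o(1)$ with $\max_i|A\triangle\phi_i(A)|=o(p)$.*

Part (a) is new. Part (b) combines the ideas of [Ta] and [MTX].

### All representations at once

Given $g_1,\dots,g_k\in G$, put
$$X_i=\tfrac12(g_i+g_i^{-1}),\qquad \mu=\frac1k\sum_iX_i\in\mathbb C[G],\qquad \lambda(\mu)=\max_{\rho\ne1}\|\rho(\mu)\|,$$
where $\rho$ ranges over irreducible representations. Thus $\lambda(\mu)$ is the second largest absolute eigenvalue of the normalized adjacency matrix of the Cayley graph.

Two random elements give a spectral gap in simple groups of Lie type of bounded rank [BG, BGGT]. Boundedly many do so in groups whose nontrivial irreducible representations all have dimension at least $|G|^c$ [Sa]. For $S_n$, Kassabov [Ka] constructed expanding generating sets of bounded size, but whether random ones expand is a well-known open problem. The best bound I know on the number of random generators is $O(n\log n)$, from [AR].

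More is known for the action of $S_n$ on $m$-tuples of distinct points. Boundedly many random permutations expand when $m$ is fixed [FJRST]. Cassidy [Ca] proved this, with the optimal gap, for $m\le n^{\alpha}$ and $\alpha<1/20$.

**Theorem 3.** *Fix $\varepsilon>0$, let $G=S_n$ or $A_n$, and let $n\to\infty$.*

*(a) If $k\ge C_\varepsilon\log\log n$, then $\lambda(\mu)\le\varepsilon$ with high probability.*

*(b) Fix $0<\delta\le1/2$. If $k\ge C_\varepsilon\log(1/\delta)$, then with high probability $\|\rho(\mu)\|\le\varepsilon$ for all irreducible $\rho$ with $1<\dim\rho\le\exp(n^{1-\delta})$.*

Part (b) implies that for every $\alpha<1$, a bounded number of random permutations gives an expander on $m$-tuples for all $m\le n^\alpha$. Whether a bounded number suffices in (a) remains open.

**Theorem 4.** *Fix $\varepsilon>0$, and let $G$ be a nonabelian finite simple group. If $k\ge C_\varepsilon\log\log|G|$, then $\lambda(\mu)\le\varepsilon$ with high probability as $|G|\to\infty$.*

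### Method

We track the *fraction* of eigenvalues above a threshold. An eigenvector with a large eigenvalue stays near the top of the spectrum when one summand is deleted. The deleted summand is independent of the remaining top spectral subspace, so by (1) its compression to that subspace is tiny. As a result, raising the threshold slightly *squares* the fraction. After about $\log\log d$ squarings no eigenvalue is left.

For $S_n$ we first run a much faster iteration, which uses each deleted generator many times along non-backtracking words.

The proof of Theorem 1 is elementary. Theorems 3 and 4 also use published character estimates, stated where they are needed.

## 2. Removing outlying eigenvalues

In this section $H_1,\dots,H_k$ are independent random Hermitian $D\times D$ matrices with
$$\|H_i\|\le1,\qquad \mathbb E|\langle x,H_iy\rangle|^2\le 2/D\quad\text{for all unit vectors }x,y. \tag{2}$$
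Let $S=\sum_iH_i$, and let $\Phi(t)$ be the fraction of eigenvalues of $S$ that exceed $t$.

**Lemma 5.** *Let $\beta\ge1$, $\gamma=\beta^2$ and $t\ge 6k/\gamma$. For all $a,b\ge0$,*
$$\mathbb E\Big[\Phi(t)\,\mathbf 1\{\Phi(t-\gamma-1)\le a,\ \Phi(t-\beta-1)\le b\}\Big]\le\gamma^2ab .$$

*Proof.* Let $S_i=S-H_i$. Let $P_i$ and $R_i$ be the spectral projections of $S_i$ for $(t-\gamma,\infty)$ and $(t-\beta,\infty)$. Put
$$Q_i=P_i-R_i,\qquad Y_i=P_iH_iP_i-Q_iH_iQ_i,\qquad Y=\sum_iY_i .$$

Let $v$ be a unit eigenvector of $S$ with eigenvalue $\lambda>t$. The vector $(\lambda-S_i)v=H_iv$ has norm at most $1$, so
$$\|(1-P_i)v\|\le1/\gamma,\qquad \|Q_iv\|\le\|(1-R_i)v\|\le1/\beta .$$
Therefore
$$\langle v,H_iv\rangle\le\langle P_iv,H_iP_iv\rangle+2/\gamma\le\langle v,Y_iv\rangle+3/\gamma .$$
Summing over $i$ gives $\langle v,Yv\rangle\ge t-3k/\gamma\ge t/2$. There are $D\Phi(t)$ orthonormal vectors $v$ of this kind. Hence
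$$D\,\Phi(t)\,t^2/4\le\|Y\|_{\rm HS}^2\le k\sum_i\|Y_i\|_{\rm HS}^2 . \tag{3}$$

Let $\mathcal A_i$ be the event that $\operatorname{rank}P_i\le aD$ and $\operatorname{rank}R_i\le bD$. By Weyl's inequality, the event in the statement implies every $\mathcal A_i$. Moreover, $\mathcal A_i$ is determined by $S_i$, which is independent of $H_i$.

Condition on $S_i$ and assume $\mathcal A_i$. In an eigenbasis of $S_i$, the matrix $Y_i$ keeps at most $2abD^2$ prescribed entries of $H_i$ and is zero elsewhere. So (2) gives $\mathbb E[\|Y_i\|_{\rm HS}^2\mathbf 1_{\mathcal A_i}]\le4abD$. By (3), the expectation in the statement is at most $16ab\,k^2/t^2\le\gamma^2ab$. ∎

**Proposition 6.** *Let $\beta\ge1$ and $J\ge0$ be integers, let $t\ge6k/\beta^2$, and let $0<\sigma<1$. If $(1+\beta)^J\log(1/\sigma)>\log D$, then*
$$\mathbb P\big(\Phi(t)\le\sigma\ \text{ and }\ \lambda_{\max}(S)>t+5\beta^2J\big)\le4\beta^5\sqrt\sigma .$$

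*Proof.* We may assume $\sigma\le1/4$. Let $u\ge t$ and $0<a<1$, and put $t_j=u+\gamma+j(\beta+1)$, where $\gamma=\beta^2$. For $j\ge1$ we have $t_j-\gamma-1\ge u$ and $t_j-\beta-1=t_{j-1}$. Lemma 5 and Markov's inequality give
$$\mathbb P\big(\Phi(u)\le a,\ \Phi(t_{j-1})\le a^{(j+1)/2},\ \Phi(t_j)>a^{(j+2)/2}\big)\le\beta^4\sqrt a .$$
Sum over $1\le j\le2\beta$. Since $\Phi(t_0)\le\Phi(u)$ and $t_{2\beta}\le u+5\beta^2$, we obtain
$$\mathbb P\big(\Phi(u)\le a,\ \Phi(u+5\beta^2)>a^{1+\beta}\big)\le2\beta^5\sqrt a .$$

Apply this with $u=t+5\beta^2i$ and $a=\sigma^{(1+\beta)^i}$, for $0\le i<J$. The failure probabilities sum to at most $4\beta^5\sqrt\sigma$. If $\Phi(t)\le\sigma$ and no failure occurs, then $\Phi(t+5\beta^2J)<1/D$, so this fraction is zero. ∎

For a representation $\pi$ of $G$, let $\tau_\pi$ be its character divided by its dimension, extended linearly to $\mathbb C[G]$. Let $\nu_\pi(u)$ be the fraction of eigenvalues of $\pi(\mu)$ whose absolute value exceeds $u$.

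**Corollary 7.** *Let $\rho$ be irreducible of dimension $d$, let $0<\varepsilon\le1$, and let $F\ge1$. If $k\ge C_\varepsilon\log(2+F^{-1}\log d)$, then*
$$\mathbb P\big(\nu_\rho(\varepsilon)\le e^{-F}\ \text{ and }\ \|\rho(\mu)\|>2\varepsilon\big)\le C_\varepsilon e^{-F/2}.$$

*Proof.* By Schur orthogonality, the matrices $\rho(X_i)$ satisfy (2). Apply Proposition 6 to them and to their negatives, with $t=\varepsilon k$, $\beta=\lceil\sqrt{6/\varepsilon}\,\rceil$, $\sigma=e^{-F}$ and $J=\lceil\log_2(2+F^{-1}\log d)\rceil$. ∎

## 3. Proofs of Theorem 1 and Corollary 2

### The upper bound

Put $H_i=\begin{pmatrix}0&U_i\\U_i^*&0\end{pmatrix}$ and $D=2d$, so that $\lambda_{\max}(S)=\|\sum_iU_i\|$. For unit vectors $x=(x_1,x_2)$ and $y=(y_1,y_2)$, the $L^2$ norm of $\langle x,H_iy\rangle$ is at most
$$d^{-1/2}\big(\|x_1\|\|y_2\|+\|x_2\|\|y_1\|\big)\le d^{-1/2}.$$
So (2) holds.

We start the iteration with the argument of [AW]. Since $e^{sH_i}\preceq\cosh s+H_i\sinh s$ and $\mathbb EH_i=0$, the Golden–Thompson inequality gives $\mathbb E\operatorname{tr}e^{sS}\le De^{ks^2/2}$. Hence $\mathbb E\Phi(t)\le e^{-t^2/(2k)}$ for $t>0$. Take
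$$t=\varepsilon k/2,\qquad\sigma=e^{-\varepsilon^2k/12},\qquad\beta=\lceil\sqrt{12/\varepsilon}\,\rceil,\qquad J=\lfloor\varepsilon^2k/200\rfloor .$$
Markov's inequality gives $\mathbb P(\Phi(t)>\sigma)\le\sqrt\sigma$. We have $t\ge6k/\beta^2$. Also $\beta^2\le20/\varepsilon$, so $t+5\beta^2J\le\varepsilon k$.

If $C$ is large, then $\log(1/\sigma)\ge1$ and $(1+\beta)^J\ge\varepsilon^{-J/2}\ge\log3d$. By Proposition 6,
$$\mathbb P\Big(\Big\|\sum_iU_i\Big\|>\varepsilon k\Big)\le5\beta^5e^{-\varepsilon^2k/24}\le e^{-\varepsilon^2k/25}.$$
The last step uses $\varepsilon^2k\ge C\log(1/\varepsilon)$. ∎

### The lower bound

Let $V=\mathbb F_2^n$ and $d=2^n$. The operators $\psi(x)\mapsto\omega(x)\psi(x+a)$, with $a\in V$ and $\omega:V\to\{\pm1\}$, form a group acting irreducibly on $\mathbb C^V$. Choose $k$ random elements $(\omega_i,a_i)$, and condition on the $a_i$.

Put $r=\lceil2\varepsilon^2k\rceil$. In the cube $\mathbb F_2^k$, the bipartite graph between the levels $r-1$ and $r$ is biregular. It therefore has a nonnegative eigenvector with eigenvalue $\lambda=\sqrt{r(k-r+1)}>\varepsilon k$. Extend this vector by zero and push it forward under the linear map $e_i\mapsto a_i$. We get a nonzero function $\psi\ge0$ on $V$ with
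$$\sum_i\psi(x+a_i)\ge\lambda\psi(x)\qquad\text{for all }x.$$
Its support has size $B\le(ek/r)^r\le\varepsilon^{-3r}\le\varepsilon^{-3}(\log d)^{3/5}$.

The support has at least $d/B^2$ disjoint translates. On each one, independently, all the $\omega_i$ are identically $1$ with probability $2^{-kB}=d^{-o(1)}$. So with high probability this happens on some translate. The corresponding translate of $\psi$ has Rayleigh quotient at least $\lambda$ for the sum of the $k$ operators. ∎

### Proof of Corollary 2

(a) Let $\rho$ be the representation of $\mathrm{Aff}(\mathbb F_p)$ on functions of mean zero. It is irreducible because the action is $2$-transitive. For $h=\mathbf 1_A-|A|/p$ we have
$$|A\triangle\phi(A)|=2\|h\|^2-2\langle h,\rho(\phi)h\rangle .$$
Now apply Theorem 1.

(b) Write $\phi_i(x)=a_ix+b_i$, and choose integers $L\to\infty$ with $k\log L=o(\log\log p)$. For $v\in[L]^k$ write $a^v=\prod_ia_i^{v_i}$. Consider the random map
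$$g(x)=a^w\Big(x+\sum_{i\le k}\sum_{v\in[L]^k}m_{i,v}b_ia^{-v}\Big),$$
where $w\in[L]^k$ and the $m_{i,v}\in[L]$ are independent and uniform. It takes at most $N=L^{k+kL^k}=p^{o(1)}$ values. Passing from $g$ to $\phi_ig$ replaces $w$ by $w+e_i$ and increases $m_{i,w+e_i}$ by $1$, provided these stay in range. So the laws of $g$ and $\phi_ig$ are within $2/L$ in total variation.

Let $q_x$ be the law of $g^{-1}x$. Take independent standard Gaussians $(\xi_y)_{y\in\mathbb F_p}$, and put
$$Z_x=\sum_y\sqrt{q_x(y)}\,\xi_y,\qquad A=\{x:Z_x>0\}.$$
The standard Gaussians $Z_x$ and $Z_{\phi_i^{-1}x}$ have correlation at least $1-2/L$. Thus $\mathbb E|A|=p/2$ and $\mathbb E|A\triangle\phi_i(A)|=O(p/\sqrt L)$.

Each $Z_x$ involves at most $N$ of the $\xi_y$, and each $\xi_y$ occurs in at most $N$ of the $Z_x$. So these $k+1$ cardinalities have variance $O(pN^2)$. Chebyshev's inequality and a union bound finish the proof. ∎

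## 4. Symmetric and alternating groups

Let $G=S_n$ or $A_n$, and let $f(g)$ be the fraction of points fixed by $g$.

### 4.1 Three lemmas

The first lemma uses the method of exposing trajectories from [BS, FJRST]. The point is that its error term does not depend on the fixed permutations $c_j,c_j'$.

**Lemma 8.** *Let $h_1,\dots,h_K$ be random elements of $G$, and let $x_L\cdots x_1$ be a reduced word in the letters $h_i^{\pm1}$, with $L\ge1$. For fixed permutations $c_j,c_j'$, put*
$$w=x_Lc_{L-1}x_{L-1}\cdots c_1x_1,\qquad w'=x_Lc'_{L-1}x_{L-1}\cdots c'_1x_1 .$$
*Let $t\ge1$ be an integer with $\kappa:=36L^2t/n\le1$. Then*
$$\mathbb Ef(w)^t\le\kappa^t,\qquad \mathbb Ef(w'^{-1}w)^t\le\Big(\kappa+\prod_{j=1}^{L-1}f(c_j'^{-1}c_j)\Big)^t .$$

*Proof.* The $t$-th moment of $f$ is the probability that $t$ independent uniform points are all fixed. Follow these points one at a time through $w$ and $w'$, revealing values of the $h_i^{\pm1}$ only when needed. At most $2Lt\le n-2$ values are revealed. So, for $A_n$ as well as $S_n$, each new value is uniform among those still available.

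Consider one starting point $\xi_0$, and condition on the history of the earlier ones. The pairs revealed so far involve a set $\mathcal T$ of at most $4L(t-1)$ points. Take further independent uniform points $\xi_j,\xi_j'$ for $1\le j\le L$, and follow the two trajectories of $\xi_0$ together, letter by letter.

When the first trajectory needs an unrevealed value of $x_j$, use $\xi_j$ if it is available, and otherwise use a fresh uniform available value. Then do the same for the second trajectory, with $\xi_j'$. This produces the correct distribution.

Set $c_0=c_0'=c_L=c_L'=1$. To each of the $2L+1$ points $\xi$, with index $j$, attach the *cluster* $\{\xi,c_j\xi,c_j'\xi\}$. The clusters are disjoint from one another and from $\mathcal T$, except with probability at most
$$\frac{3(2L+1)|\mathcal T|+9\binom{2L+1}2}{n}\le\kappa .$$

Assume they are disjoint. We claim that, just after $x_j$ is applied:

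- the first trajectory is at $\xi_j$;
- the second is at $\xi_j$ if $c_i\xi_i=c_i'\xi_i$ for all $i<j$, and at $\xi_j'$ otherwise.

By induction, the arguments of $x_j$ lie in clusters of index $j-1$. The only earlier pairs meeting these clusters were revealed at step $j-1$. They do not determine $x_j$ there, because the word is reduced. The points $\xi_j,\xi_j'$ lie in no earlier pair, so they are available. This proves the claim.

Thus $w\xi_0=\xi_L\ne\xi_0$. Also, $w\xi_0=w'\xi_0$ forces $c_j\xi_j=c_j'\xi_j$ for all $1\le j<L$, an event of probability $\prod_jf(c_j'^{-1}c_j)$. Multiplying the conditional bounds for the $t$ starting points gives the result. ∎

The second lemma is a counting form of the matrix-valued Ihara–Bass correspondence; compare [BC].

**Lemma 9.** *Let $K\ge4$, and let $Y_1,\dots,Y_K$ be Hermitian matrices of norm at most $1$. For every $L\ge1$, the number of eigenvalues of $\sum_iY_i$ of absolute value greater than $3\sqrt K$ is at most*
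$$\sum\|Y_{i_1}Y_{i_2}\cdots Y_{i_L}\|_{\rm HS}^2,$$
*where the sum is over the sequences with $i_j\ne i_{j+1}$ for all $j$.*

*Proof.* Let $B$ be the block operator $(Bv)_i=\sum_{j\ne i}Y_jv_j$. For $0\le z\le z_0:=K^{-1/2}$, put $H(z)=\sum_jzY_j(1+zY_j)^{-1}$. This matrix is Hermitian, and $H(0)=0$. Since $y/(1+y)\ge y-2y^2$ for $|y|\le1/2$,
$$H(z_0)\succeq z_0\sum_jY_j-2 .$$
Suppose $\sum_jY_j$ has $N_+$ eigenvalues above $3\sqrt K$. Then each of the top $N_+$ ordered eigenvalues of $H(z)$ takes the value $1$ somewhere in $(0,z_0)$.

If $H(z)y=y$, put $v_j=(1+zY_j)^{-1}y$. Then $(Bv)_i=y/z-Y_iv_i=v_i/z$, and the map $y\mapsto v$ is injective. So $B$ has at least $N_+$ real eigenvalues above $\sqrt K$, counted with multiplicity. Replacing each $Y_j$ by $-Y_j$ handles the negative eigenvalues.

By Schur's inequality, the number we want is at most $K^{-L}\|B^L\|_{\rm HS}^2$. Each block of $B^L$ is a sum of at most $K^{L-1}$ of the displayed products, and each product occurs in at most $K$ blocks. The Cauchy–Schwarz inequality finishes the proof. ∎

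For a polynomial $P=\sum_j p_jx^j$, write $P^+=\sum_j|p_j|x^j$. For $x\ge0$, the quantity $P^+(x)$ is subadditive and submultiplicative in $P$.

**Lemma 10.** *Let $0<\varepsilon\le1/10$ and $J\ge1$, and put $\eta=\varepsilon/16$ and $\Delta=\varepsilon/(3J)$. There is $\Lambda\in[2,e^{C_\varepsilon J}]$ with the following property. Whenever $a\ge\varepsilon$, $b=a+\Delta\le1$ and $r$ is a positive integer, there is an even real polynomial $P$ with*
$$0\le P\le1\text{ on }[-1,1],\qquad P\ge1-\eta\text{ on }[b,1],\qquad P^+(a)\le e^{-r},\qquad P^+(1)\le e^{\Lambda r}.$$

*Proof.* Put $\zeta=\eta/2$. Choose an even integer $\ell=O_\varepsilon(J)$ with $(1-\Delta)^\ell\le\zeta^2$, so that $(a/b)^\ell\le\zeta^2$. Let
$$N=\lceil\zeta^{-1}b^{-\ell}\rceil,\qquad R(x)=1-(1-x^\ell)^N .$$
Then $0\le R\le1$ on $[-1,1]$, and $R\ge1-e^{-1/\zeta}\ge1-\zeta$ on $[b,1]$. Also $R^+(a)\le e^{2\zeta}-1\le3\zeta$ and $R^+(1)=2^N-1$. Define
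$$P=\sum_{i=r}^{2r}\binom{2r}iR^i(1-R)^{2r-i}.$$
On $[-1,1]$ this is a binomial tail probability. By Markov's inequality it is at least $1-2\zeta$ on $[b,1]$. Finally,
$$P^+(a)\le4^r(3\zeta)^r2^r\le e^{-r},\qquad P^+(1)\le2^{2r(N+1)} .$$
So we may take $\Lambda=2\lceil\zeta^{-1}\varepsilon^{-\ell}\rceil+2$. ∎

### 4.2 The fast iteration

Fix $0<\varepsilon\le1/10$. For Theorem 3(b), $\delta$ is the given constant. For Theorem 3(a), put $\delta=C_1\log\log n/\log n$, with $C_1=C_1(\varepsilon)$ chosen below.

Let $\delta_j=\frac34(\frac45)^j$, and let $J$ be least with $\delta_J\le\delta$. Then $1\le J=O(\log(1/\delta))$ and $\delta_J\ge4\delta/5$. Take $\eta,\Delta,\Lambda$ from Lemma 10, and put
$$\theta=n^{-\delta/20},\qquad s_j=n^{1-\delta_j},\qquad t_j=\lceil\theta s_j\rceil,\qquad u_j=\varepsilon+3j\Delta,\qquad K=\lceil(12/\varepsilon)^2\rceil .$$
Thus $s_0=n^{1/4}$ and $u_J=2\varepsilon$. We have $\Lambda\le\delta^{-O_\varepsilon(1)}$, with an exponent independent of $C_1$. So we can choose $C_1$ such that, in both cases,
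$$\theta\Lambda^2\log n\to0 . \tag{4}$$

Say that a representation $\pi$ of $G$ has *depth* $s$ if
$$|\tau_\pi(g)|\le e^{-s}\quad\text{whenever } f(g)\le\theta .$$
The permutation representation $\pi_t$ on $[n]^t$ has normalized character $f^t$, so it has depth $t$ for large $n$. Define the events
$$\mathcal E_j=\big\{\nu_{\pi_{t_j}}(u_j)\le e^{-t_j/(6\Lambda)}\big\}.$$

**Proposition 11.** *Suppose that $K$ divides $k$, that $k\ge C_\varepsilon J$, and that $n$ is large. Let $\pi$ have depth $s$.*

*(i) If $C_\varepsilon\le s\le s_0$, then $\mathbb E\,\nu_\pi(u_0)\le e^{-s/3}$.*

*(ii) If $1\le j\le J$ and $s_{j-1}\le s\le s_j$, then $\mathbb E[\nu_\pi(u_j)\mathbf 1_{\mathcal E_{j-1}}]\le e^{-s/(3\Lambda)}$.*

*Proof of (i).* Let $\ell=2\lfloor s/(4\log(1/\varepsilon))\rfloor$. By Kesten's bound [Ke], a random word of length $\ell$ is trivial in the free group with probability at most $(\sqrt{2k-1}/k)^\ell\le\varepsilon^{2\ell}$.

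For any other word $w$, apply Lemma 8 to its reduced form, with $t=\lceil s\rceil$. Here $\kappa=O(n^{-1/4})\le\theta/3$, so $\mathbb P(f(w)>\theta)\le e^{-s}$. Hence
$$\mathbb E\,\nu_\pi(\varepsilon)\le\varepsilon^{-\ell}\,\mathbb E\,\tau_\pi(\mu^\ell)\le\varepsilon^\ell+2\varepsilon^{-\ell}e^{-s}\le(\varepsilon^{-2}+2)e^{-s/2}\le e^{-s/3}.$$

*Proof of (ii).* By the assumption on $k$, we may assume $K/k\le\eta\Delta$. Put
$$t=t_{j-1},\qquad r=\lfloor\theta^2s_{j-1}\rfloor,\qquad M=\lfloor s/(4\Lambda r)\rfloor,\qquad L=M+1 .$$
We have $r\to\infty$, and (4) gives $M\to\infty$. Let $P$ be the polynomial of Lemma 10 for this $r$, with $a=u_{j-1}+\Delta$ and $b=u_j-\Delta$.

Partition $[k]$ into blocks $I$ of size $K$. For each block put
$$Z_I=\sum_{i\in I}X_i,\qquad\mu_I=\mu-Z_I/k,\qquad T_I=P(\mu_I),\qquad A_I=\pi(T_I)^{1/2}.$$
Let $\Pi_I$ be the spectral projection of $A_I\pi(Z_I)A_I$ for the eigenvalues of absolute value greater than $3\sqrt K$.

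**Step 1: deleting a block.** Let $v$ be a unit eigenvector of $\pi(\mu)$ with eigenvalue $\lambda$, where $|\lambda|>u_j$. Then $\|(\lambda-\pi(\mu_I))v\|\le\eta\Delta$. So the component of $v$ in the spectral subspace of $\pi(\mu_I)$ for $[-b,b]$ has norm at most $\eta$. It follows that $\|v-A_Iv\|\le2\eta$. Therefore
$$\varepsilon k\le\sum_I|\langle v,\pi(Z_I)v\rangle|\le\sum_I\big(4\eta K+3\sqrt K+K\langle v,\Pi_Iv\rangle\big)\le\frac{\varepsilon k}2+K\sum_I\langle v,\Pi_Iv\rangle .$$
Summing over orthonormal eigenvectors $v$ gives
$$\nu_\pi(u_j)\le\frac2\varepsilon\cdot\frac Kk\sum_I\frac{\operatorname{rank}\Pi_I}{\dim\pi}. \tag{5}$$

**Step 2: using the previous stage.** Fix $I$, and write
$$T_I=\sum_{c\in G}\alpha(c)c,\qquad P^+(\mu_I)=\sum_{c\in G}\alpha^+(c)c .$$
Since $\mu_I$ is a symmetric nonnegative measure of mass at most $1$, we have $|\alpha|\le\alpha^+$ and $\sum_c\alpha^+(c)\le e^{\Lambda r}$.

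On $\mathcal E_{j-1}$, Weyl's inequality shows that at most a fraction $e^{-t/(6\Lambda)}$ of the eigenvalues of $\pi_t(\mu_I)$ exceed $a$ in absolute value. Hence
$$\sum_{c,c'}\alpha^+(c)\alpha^+(c')f(c'^{-1}c)^t=\tau_{\pi_t}\big(P^+(\mu_I)^2\big)\le e^{-2r}+e^{2\Lambda r-t/(6\Lambda)}\le2e^{-2r}. \tag{6}$$
The last inequality uses $r\le\theta t$ and (4).

The left side of (6) depends only on the $g_i$ with $i\notin I$. So we may replace $\mathcal E_{j-1}$ by the larger event that this left side is at most $2e^{-2r}$. Condition on values of these $g_i$ for which it holds. The remaining expectations are over the $g_i$ with $i\in I$, which are still independent and uniform.

**Step 3: non-backtracking words.** Apply Lemma 9 to the matrices $A_I\pi(X_i)A_I$, $i\in I$. In each product, discard the two outer contractions $A_I$ and expand $X_i=\frac12(g_i+g_i^{-1})$. By convexity,
$$\mathbb E\,\frac{\operatorname{rank}\Pi_I}{\dim\pi}\le K^L\max\mathbb E\,\tau_\pi(W^*W),\qquad W=x_LT_Ix_{L-1}\cdots T_Ix_1 . \tag{7}$$
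The maximum is over reduced words $x_L\cdots x_1$ in the letters $g_i^{\pm1}$, $i\in I$. With $w,w'$ as in Lemma 8,
$$\mathbb E\,\tau_\pi(W^*W)\le\sum_{c,c'\in G^M}\ \prod_{i=1}^M\alpha^+(c_i)\alpha^+(c_i')\ \big|\mathbb E\,\tau_\pi(w'^{-1}w)\big| .$$

We use Lemma 8 with the exponent $\lceil s\rceil$. Since $L\le s/r\le2\theta^{-2}n^{\delta_j/4}$ and $n^{-\delta_j/2}\le\theta^8$,
$$\kappa=36L^2\lceil s\rceil/n=O(\theta^{-4}n^{-\delta_j/2})=O(\theta^4).$$
In particular $\kappa\le\theta/6$. Let $\omega=\prod_{i=1}^Mf(c_i'^{-1}c_i)$. If $\omega\le\theta/6$, then Lemma 8 and Markov's inequality give $\mathbb P(f(w'^{-1}w)>\theta)\le e^{-s}$. If $\omega>\theta/6$, we use $|\tau_\pi|\le1$. In both cases,
$$\big|\mathbb E\,\tau_\pi(w'^{-1}w)\big|\le2e^{-s}+(6\omega/\theta)^t .$$
The sum over $c,c'$ now factors, and (6) gives
$$\mathbb E\,\tau_\pi(W^*W)\le2e^{-s+2\Lambda rM}+(6/\theta)^t\,(2e^{-2r})^M . \tag{8}$$

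By the choice of $M$, we have $2\Lambda rM\le s/2$ and $2rM=(\frac12-o(1))s/\Lambda$. Since $r\to\infty$, we have $L=o(s/\Lambda)$. By (4), $t\log(6/\theta)=O(\theta s\log n)=o(s/\Lambda)$. Combining (5), (7) and (8),
$$\mathbb E[\nu_\pi(u_j)\mathbf 1_{\mathcal E_{j-1}}]\le\exp\big(-(\tfrac12-o(1))\,s/\Lambda\big),$$
uniformly in $j$, $s$, $\pi$ and $k$. ∎

### 4.3 Proof of Theorem 3

It suffices to prove the bounds with $O(\varepsilon)$ in place of $\varepsilon$. After discarding fewer than $K$ generators, we may assume that $K$ divides $k$.

We have $n^{1/5}\le t_0\le s_0$. For $1\le j\le J$ we have $s_j/s_{j-1}\ge\theta^{-4}$, so $s_{j-1}\le t_j\le s_j$. Apply Proposition 11 and Markov's inequality successively to $\pi_{t_0},\pi_{t_1},\dots$. This shows that $\mathcal E=\bigcap_{j<J}\mathcal E_j$ fails with probability at most $J\exp(-n^{1/5}/(6\Lambda))=o(1)$.

Let $\rho$ range over the irreducible representations of $S_n$ of dimension $d>1$. In case (b), we also require $\log d\le2n^{1-\delta}$. Müller and Schlage-Puchta [MS, Theorem 1] proved that, for large $n$,
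$$|\tau_\rho(g)|\le d^{-\log(n/y)/(32\log n)},\qquad y=\max(1,nf(g)).$$
So $\rho$, restricted to $G$, has depth
$$s(\rho)=\min\big(\tfrac{\delta}{640}\log d,\ n^{1-\delta}\big)\le s_J .$$
This tends to infinity uniformly in $\rho$, since $d\ge n-1$ and $\delta\log n\to\infty$.

Put $F(\rho)=s(\rho)/6$ if $s(\rho)\le s_0$, and $F(\rho)=s(\rho)/(6\Lambda)$ otherwise. Proposition 11 and Markov's inequality give
$$\mathbb P\big(\mathcal E\text{ and }\nu_\rho(2\varepsilon)>e^{-F(\rho)}\big)\le e^{-F(\rho)}. \tag{9}$$
Moreover,
$$\frac{\log d}{F(\rho)}\le6\Lambda\max\Big(\frac{640}\delta,\frac{\log d}{n^{1-\delta}}\Big)\le\delta^{-O_\varepsilon(1)} .$$
In case (a), the last inequality uses $\log d\le n\log n$ and $n^\delta=(\log n)^{C_1}$.

Corollary 7 therefore applies as soon as $k\ge C_\varepsilon\log(1/\delta)$, and this holds in both cases. Together with (9), it gives
$$\mathbb P\big(\mathcal E\text{ and }\|\rho(\mu)\|>4\varepsilon\big)=O_\varepsilon(e^{-F(\rho)/2}). \tag{10}$$
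When $G=A_n$, we apply Corollary 7 to each irreducible constituent of the restriction of $\rho$. There are at most two, each of dimension at least $d/2$, so this only replaces $F(\rho)$ by $F(\rho)-\log2$. Every representation of $A_n$ covered by the theorem arises in this way.

It remains to sum (10) over $\rho$. Define the *level* $m\ge1$ of $\rho$ to be $n$ minus the length of the longest row or column of its Young diagram. By the usual bound on the partition function, there are at most $e^{C\sqrt m}$ representations of level $m$. The standard estimates $d\ge\binom{n-m}m$ for $m\le n/4$, and $d\ge e^{cn}$ for $m\ge n/4$ [LiS, §2], give
$$\log d\ge c\,m\log(2n/m).$$

- If $s(\rho)\le s_0$, then $m\le\sqrt n$ for large $n$, and so $F(\rho)\ge c\,m\,\delta\log n$. Here $\delta\log n\to\infty$.
- If $s(\rho)>s_0$, then $F(\rho)\ge\max(m,n^{1/4})/(\log n)^{O_\varepsilon(1)}$. In case (a) this uses $n^{1-\delta}=n/(\log n)^{C_1}$. In case (b), the minimum defining $s(\rho)$ is always its first term.

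It follows that $\sum_\rho e^{-F(\rho)/2}\to0$. Finally, in case (a), the sign character of $S_n$ is handled by the law of large numbers, since $k\to\infty$. ∎

## 5. Proof of Theorem 4

By Theorem 3 and the classification of finite simple groups, we may assume that $G$ is a large group of Lie type. We will transfer expansion from one permutation representation to all representations.

**Lemma 12.** *There is an absolute constant $c_0\in(0,1/2)$ such that every sufficiently large simple group $G$ of Lie type acts transitively on a set $\Omega$ with the following properties.*

1. *$\mathbb C^\Omega$ has at most $1/c_0$ distinct irreducible constituents.*
2. *$G$ has at most $|\Omega|^{1/c_0}$ irreducible representations, and $|\Omega|\to\infty$ with $|G|$.*
3. *If $g$ fixes fewer than $|\Omega|^{1/2}$ points, then $|\tau_\rho(g)|\le|\Omega|^{-c_0}$ for every nontrivial irreducible $\rho$.*

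*Proof.* A simple group of untwisted rank $r$ over $\mathbb F_q$ has $O(q^r)$ conjugacy classes [FG]. This gives property 2 for both choices of $\Omega$ below.

Suppose first that $G$ is classical, with natural module $\mathbb F_Q^n$ and $n\ge12$. Let $\Omega$ be the set of singular one-dimensional subspaces; in the linear and symplectic cases, take all one-dimensional subspaces. The action has rank at most $3$, which gives property 1.

Every three-dimensional subspace contains a point of $\Omega$. By averaging, a subspace of dimension $m\ge3$ contains at least $(Q^m-1)/(Q^3-1)\ge Q^{m-3}$ points of $\Omega$. In particular $Q^{n-3}\le|\Omega|\le Q^n$.

Let $\operatorname{supp}g$ be the least codimension of an eigenspace of a lift of $g$, over $\overline{\mathbb F}_Q$. If $\operatorname{supp}g\le n/4$, this eigenspace is defined over $\mathbb F_Q$, and $g$ fixes at least $Q^{3n/4-3}\ge|\Omega|^{1/2}$ points. Otherwise we use the bound
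$$|\tau_\rho(g)|\le(\dim\rho)^{-c\operatorname{supp}(g)/n}$$
of Larsen and Tiep [LT], together with $\dim\rho\ge Q^{cn}$ [LaS]. This gives property 3.

The remaining groups have bounded rank. Take $\Omega=G/B$, with $B$ a Borel subgroup, so that $q^c\le|\Omega|\le q^C$. Property 1 follows from the Bruhat decomposition. Property 3 follows from Gluck's bound $|\tau_\rho(g)|\le Cq^{-1/2}$ for $g\ne1$ [Gl]. ∎

Assume $\varepsilon\le1/2$, and put $\eta=\varepsilon^{2/c_0}$. Let $\mathcal E$ be the event that $\mu$ has norm at most $\eta$ on the functions of mean zero on $\Omega$. By Theorem 1 and property 1, $\mathbb P(\mathcal E)\to1$ when $k\ge C_\varepsilon\log\log|G|$.

Let $\ell$ be the least even integer with $\eta^\ell\le1/|\Omega|$. On $\mathcal E$, an element with law $\mu^\ell$ has on average at most $1+|\Omega|\eta^\ell\le2$ fixed points. So by Markov's inequality and property 3, every nontrivial irreducible $\rho$ satisfies
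$$\nu_\rho(\varepsilon)\le\varepsilon^{-\ell}\tau_\rho(\mu^\ell)\le\varepsilon^{-\ell}\big(|\Omega|^{-c_0}+2|\Omega|^{-1/2}\big)\le3\varepsilon^{-2}|\Omega|^{-c_0/2}.$$
Corollary 7 now gives
$$\mathbb P\big(\mathcal E\text{ and }\|\rho(\mu)\|>2\varepsilon\big)=O_\varepsilon(|\Omega|^{-c_0/4}). \tag{11}$$

To make this summable, put $m=\lceil8/(c_0^2\varepsilon)\rceil$ and split the generators into $m$ blocks of size $\lfloor k/m\rfloor$, with fewer than $m$ left over. After enlarging $C_\varepsilon$, the argument above applies to each block. With high probability, every block satisfies its own event $\mathcal E$.

Fix $\rho$. The blocks are independent, so the event in (11) occurs for at least $\varepsilon m$ of them with probability $O_\varepsilon(|\Omega|^{-2/c_0})$. By property 2, with high probability this happens for no $\rho$. Then
$$\lambda(\mu)\le2\varepsilon+\varepsilon+m/k\le4\varepsilon .$$
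Rescaling $\varepsilon$ completes the proof. ∎
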